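\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\operatorname{\mathsf{P}}}
\newcommand{\E}{\operatorname{\mathsf{E}}}
\newcommand{\Cov}{\operatorname{\mathsf{Cov}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varepsilon}
\newcommand{\W}{W_\infty}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title{On the Chernoff bound as a probability density}
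\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Inequalities of the Bennett--Hoeffding type come from the Chernoff bound $e^{-I}$, where $I$ is the Cram\'er transform, and they are known to miss a factor. It is shown that nothing is missing, up to a bounded shift, if $e^{-I}$ is read as a density. Every sum $S$ of independent bounded random vectors in $\R^d$ can be coupled with a random vector $Y$ whose density is proportional to $e^{-I}$, so that almost surely $|S-Y|$ is at most an absolute constant times the total size of the $d$ largest summands. The order of this bound is optimal. This gives two-sided estimates of $\PP(S\in A)$ for all Borel sets $A$, in all zones of deviations, uniformly in the number and the distributions of the summands. Since $Y$ is log-concave, the result is also a Shapley--Folkman theorem for measures, and it yields Brunn--Minkowski and Gaussian isoperimetric inequalities for such sums.
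\end{abstract}

{\small\tableofcontents}

\section{Introduction}\label{intro}

Let $X_1,\dots,X_n$ be independent bounded random vectors (r.v.'s) in $\R^d$, and let $S:=X_1+\dots+X_n$. The cumulant generating function and the Cram\'er transform of $S$ are
\begin{equation}\label{eq:LaI}
\La_S(\theta):=\ln\E e^{\ip\theta S},\qquad
I_S(x):=\sup_{\theta\in\R^d}\big(\ip\theta x-\La_S(\theta)\big).
\end{equation}
For $d=1$ and $x\ge\E S$ the Chernoff bound reads
\begin{equation}\label{eq:chernoff}
\PP(S\ge x)\le e^{-I_S(x)}.
\end{equation}
If $\E X_i=0$, $X_i\le y$ and $\sum_i\E X_i^2=\si^2$, then \eqref{eq:chernoff} and an upper bound on $\La_S$ give the Bennett--Hoeffding \cite{bennett,hoeff} inequality
\[
\PP(S\ge x)\le\exp\Big\{\frac xy-\Big(\frac xy+\frac{\si^2}{y^2}\Big)\ln\Big(1+\frac{xy}{\si^2}\Big)\Big\},\qquad x\ge0.
\]
Its refinement by Pinelis and Utev \cite{pin-utev} is obtained in the same way. In both cases the bound on $\La_S$ is exact, and the loss occurs in \eqref{eq:chernoff}. For the standard normal law, for instance, \eqref{eq:chernoff} misses a factor of the order of $1/x$.

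This factor was restored for various classes of distributions by Eaton \cite{eaton}, Pinelis \cite{pin94}, Talagrand \cite{talag} and Bentkus \cite{bent}. The starting point of the present paper is the work of Pinelis \cite{pin09}, who replaced the exponential functions by a much larger class of moment functions and obtained
\begin{equation}\label{eq:pin}
\PP(S\ge x)\le\tfrac{2e^3}9\,\PP^{\mathsf{LC}}(\eta\ge x).
\end{equation}
Here $\eta$ is the sum of a normal and a centered Poisson variable, and $\PP^{\mathsf{LC}}$ is the least log-concave majorant of its tail. Under first-moment constraints, several extremal problems of this kind have recently been solved exactly \cite{vt,ling,csw}. These results are one-dimensional, and they concern the worst case over a class of distributions.

One may ask instead how much $I_S$ says about the distribution of a \emph{given} sum. The classical answers are asymptotic. They include the saddlepoint approximation \cite{daniels}, the Bahadur--Rao theorem \cite{br}, and its multidimensional versions \cite{ney,iltis}. The factor in front of $e^{-I_S}$ there depends on the lattice or smoothness properties of the summands and on the geometry of the set, and the error terms depend on the distribution. Zaitsev's normal approximation \cite{zaitsev} is uniform and covers all Borel sets, but its error is additive, so it does not determine small probabilities. The closest precedents for what is done below are Tusn\'ady's inequality \cite{bm} and especially the inequality of Zubkov and Serov \cite{zs}. The latter says that, for a binomial $S$, the value $\PP(S\le k)$ lies between the values of $\Phi\big(\operatorname{sign}(x-\E S)\sqrt{2I_S(x)}\big)$ at $x=k$ and $x=k+1$, where $\Phi$ is the standard normal distribution function. Its only error is a shift by the size of one summand.

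In this paper we obtain a result with an error of that kind for all sums of independent bounded r.v.'s, all dimensions and all Borel sets. Up to an almost surely (a.s.) bounded perturbation, whose size does not depend on $n$, the sum $S$ has a density proportional to $e^{-I_S}$.

Here is why one may expect this. The saddlepoint density is proportional to $e^{-I_S(x)}\det\nabla^2\La_S(\theta)^{-1/2}$, where $\theta=\nabla I_S(x)$. For bounded summands, the logarithm of the determinant is a Lipschitz function of $\theta$. Multiplying $e^{-I_S}$ by $e^{\ip v{\nabla I_S}}$ amounts, to the first order, to a translation by $v$. So the determinant should only move mass by a bounded distance. However, $S$ need not have a density, and the matrix $\nabla^2\La_S(\theta)$ may have eigenvalues of all sizes and eigenvectors that turn with $\theta$. For $d\ge2$ there is also no quantile transform to supply the coupling.

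\section{Statements of the main results}\label{results}

Let $y_i$ be the diameter of the support of $X_i$ in the Euclidean norm $|\cdot|$. Number the summands so that $y_1\ge y_2\ge\cdots$, and put $y_i:=0$ for $i>n$. For $A\subseteq\R^d$ and $r\ge0$ let
\[
A^r:=\{x\colon\operatorname{dist}(x,A)\le r\},\qquad A^{-r}:=\R^d\setminus(\R^d\setminus A)^r.
\]

\begin{definition}
The \emph{Chernoff law} of $S$ is the probability measure $\nu_S$ whose density, with respect to the Lebesgue measure on the affine hull of the support of $S$, is proportional to $e^{-I_S}$.
\end{definition}

Since $I_S$ is convex, $\nu_S$ is log-concave. Its support is the convex hull of the support of $S$. The map $S\mapsto\nu_S$ commutes with invertible affine transformations.

\begin{theorem}\label{th:main}
There is an absolute constant $C_0$ with the following property. For all $d$, all $n$, and all independent bounded r.v.'s $X_1,\dots,X_n$ in $\R^d$, one can define $S$ and a r.v.\ $Y\sim\nu_S$ on one probability space so that
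\begin{equation}\label{eq:main}
|S-Y|\le R:=C_0\,(y_1+\dots+y_d)\quad\text{a.s.}
\end{equation}
In particular, for every Borel set $A\subseteq\R^d$,
\begin{equation}\label{eq:sets}
\nu_S(A^{-R})\le\PP(S\in A)\le\nu_S(A^R).
\end{equation}
\end{theorem}

All proofs are given in Section~\ref{proofs}. Note that \eqref{eq:sets} contains neither a constant factor nor an additive error. If $|X_i|\le y$ for all $i$, then $R\le2C_0\,dy$. This dependence on the dimension cannot be improved.

\begin{proposition}\label{prop:opt}
For each $d$ there are sums with $y_1=\dots=y_d=1$ such that
\begin{enumerate}
\item[(i)] no coupling with $Y\sim\nu_S$ satisfies $|S-Y|\le d/25$ a.s.;
\item[(ii)] no coupling with any log-concave $Y$ satisfies $|S-Y|<\sqrt d/4$ a.s.
\end{enumerate}
\end{proposition}

We do not know whether some other log-concave law always achieves the order $\sqrt d$.

The Shapley--Folkman--Starr theorem \cite{starr} says that a sum of compact sets in $\R^d$ is close to a convex set, with an error controlled by the $d$ largest summands. Theorem~\ref{th:main} says the same about measures, with convolution in place of the sum of sets and log-concavity in place of convexity. (Exact log-concavity of high convolution powers was studied for lattice laws on the line in \cite{or}.) Thus inequalities for log-concave measures pass to arbitrary convolutions. Here are two instances.

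\begin{corollary}\label{cor:BM}
For all nonempty Borel sets $A_0,A_1\subseteq\R^d$ and all $\alpha\in(0,1)$,
\[
\PP\Big(S\in\big((1-\alpha)A_0+\alpha A_1\big)^{2R}\Big)\ge\PP(S\in A_0)^{1-\alpha}\,\PP(S\in A_1)^\alpha.
\]
\end{corollary}

In particular, if $S$ is symmetric and $A$ is a symmetric convex set, one has the Anderson-type inequality $\PP(S\in A+x)\le\PP(S\in A^{2R})$ for all $x$.

\begin{corollary}\label{cor:iso}
Let $X_i=\xi_iv_i$, where $\xi_i$ are independent with values in $[-1,1]$, and $v_i\in\R^d$ satisfy $\sum_i\ip{v_i}e^2\le\si^2$ for all unit vectors $e$. Then for all Borel sets $A$ and all $r\ge0$,
\[
\PP(S\in A^{2R+r})\ge\Phi\big(\Phi^{-1}(\PP(S\in A))+r/\si\big).
\]
So, if $f$ is $1$-Lipschitz and $m$ is a median of $f(S)$, then
\[
\PP\big(f(S)>m+2R+r\big)\le1-\Phi(r/\si).
\]
\end{corollary}

This is the setting of \cite{eaton,pin94}. Here the normal tail appears with the factor $1$, at the price of a shift, and $f$ need not be linear or convex.

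Since $R$ does not depend on $n$, Theorem~\ref{th:main} extends to limits of sums.

\begin{corollary}\label{cor:ID}
Let $\eta$ be an infinitely divisible r.v.\ in $\R^d$, not concentrated on a hyperplane, whose L\'evy measure is supported by $\{|x|\le y\}$. Then $\eta$ can be coupled with $Y\sim\nu_\eta$ so that $|\eta-Y|\le2C_0\,dy$ a.s.
\end{corollary}

\begin{remark}
Suppose that the $y_i$ are measured in an arbitrary norm. By John's theorem and affine invariance, \eqref{eq:main} holds in that norm with $C_0\sqrt d$ in place of $C_0$.
\end{remark}

\begin{remark}
In contrast with \eqref{eq:pin}, Theorem~\ref{th:main} does not extend to martingales. The simple random walk stopped at $\pm N$ converges in distribution to a two-point law, which cannot be coupled with a log-concave law within a distance less than $N/2$.
\end{remark}

\section{Computation and comparison of the bounds}\label{comp}

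\subsection{Computation}

Suppose that $S$ is not concentrated on a hyperplane. Then $\nabla\La_S$ is a diffeomorphism of $\R^d$ onto the interior of the support of $\nu_S$. Hence $Y=\nabla\La_S(\Theta)$, where $\Theta$ has a density proportional to
\[
\exp\big\{\La_S(\theta)-\ip\theta{\nabla\La_S(\theta)}\big\}\,\det\nabla^2\La_S(\theta).
\]
Since $\La_S=\sum_i\La_{X_i}$, no convolution has to be computed. For identically distributed summands, with $I:=I_{X_1}$ and $r:=C_0dy_1/n$, \eqref{eq:sets} becomes
\[
\frac{\int_{A^{-r}}e^{-nI(x)}\,dx}{\int_{\R^d}e^{-nI(x)}\,dx}
\le\PP\Big(\frac Sn\in A\Big)\le
\frac{\int_{A^{r}}e^{-nI(x)}\,dx}{\int_{\R^d}e^{-nI(x)}\,dx}.
\]
This form of Cram\'er's theorem holds for every $n$ and every Borel set $A$.

\subsection{Comparison}

Let $d=1$ and $x>\E S$, with $x$ inside the support of $\nu_S$. By convexity,
\[
\nu_S([x,\infty))\le\frac{e^{-I_S(x)}}{I_S'(x)\int_\R e^{-I_S}}.
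\]
The denominator supplies the factor missing in \eqref{eq:chernoff}. For the standard normal law it equals $x\sqrt{2\pi}$.

Now consider the class $\mathcal S$ studied in \cite{pin09}. For $\si,y>0$ and $\vp\in(0,1)$, it consists of all finite sums of independent real $X_i$ with
\[
X_i\le y,\quad\E X_i\le0,\quad\sum_i\E X_i^2\le\si^2,\quad\sum_i\E(X_i)_+^3\le\vp\si^2y.
\]
The variable $\eta$ in \eqref{eq:pin} has
\[
\La_\eta(\theta)=(1-\vp)\si^2\frac{\theta^2}2+\vp\si^2\,\frac{e^{\theta y}-1-\theta y}{y^2},
\]
and $\operatorname{PU}(x):=e^{-I_\eta(x)}$ is, for $x\ge0$, the Pinelis--Utev bound.

\begin{proposition}\label{prop:PU}
Let $G(x):=\int_x^\infty\operatorname{PU}\big/\int_\R\operatorname{PU}$. Then for all real $x$,
\[
G(x+2C_0y)\le\sup_{S\in\mathcal S}\PP(S\ge x)\le\tfrac{2e^3}9\,G(x-2C_0y).
\]
\end{proposition}

In \cite[Proposition~3.14]{pin09} the tail of $\eta$ is compared with $\operatorname{PU}(x)$ up to powers of $x$, with constants depending on $\si$, $y$ and $\vp$. Proposition~\ref{prop:PU} is uniform in these parameters. On the other hand, we have not computed $C_0$, and the proof gives a large value. For numerical work on the line the bounds of \cite{pin09} remain preferable.

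\section{Proofs}\label{proofs}

Subsection~\ref{proofs1} contains the statements of six lemmas and the deduction of all the results from them. The lemmas are proved in Subsection~\ref{proofs2}.

\subsection{Statements of lemmas, and proofs of the theorem, corollaries, and propositions}\label{proofs1}

Below, $C$ denotes positive absolute constants, and the constants in $O(\cdot)$ are absolute. For matrices, $\|\cdot\|$ is the operator norm, $\preceq$ is the order of quadratic forms, and a scalar stands for that multiple of the identity. We write $B(z,r)$ for a closed ball and $F^*$ for the Legendre transform of $F$. The relation $\W(\alpha,\beta)\le r$ means that the laws $\alpha$ and $\beta$ have a coupling at distance at most $r$ a.s. It is preserved by weak limits, and $\W$ obeys the triangle inequality. Three known facts will be used.

\begin{enumerate}
\item[(F1)] \cite{strassen} $\W(\alpha,\beta)\le r$ if and only if $\alpha(A)\le\beta(A^r)$ for all closed $A$.
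\item[(F2)] \cite{bl,bakry,caff} Call a law $\pi$ \emph{$t$-strongly log-concave} if it has a density $e^{-V(x)-|x|^2/(2t)}$ with $V\colon\R^d\to(-\infty,\infty]$ convex. Then its covariance matrix is $\preceq t$, and $\pi(A^r)\ge\Phi\big(\Phi^{-1}(\pi(A))+r/\sqrt t\big)$ for Borel $A$ and $r\ge0$.
\item[(F3)] \cite[Theorem~8.2.1]{ags} Let a weakly continuous family of laws $(\alpha_t)$, on a compact time interval, satisfy $\partial_t\alpha_t+\dv(v_t\alpha_t)=0$ in the sense of distributions, where $v$ is Borel and $\iint|v_t|^2d\alpha_t\,dt<\infty$. Then there is a random absolutely continuous path $(x_t)$ with $x_t\sim\alpha_t$ for all $t$ and $\dot x_t=v_t(x_t)$ for almost all $t$.
\end{enumerate}

The first lemma makes rigorous the heuristic given in the Introduction. Call a smooth function $F\colon\R^d\to\R$ \emph{$\tau$-regular} if each of its derivatives of order at least $2$ is bounded and $H:=\nabla^2F$ satisfies
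\begin{equation}\label{eq:reg}
H\succeq\tau,\qquad-H\preceq\partial_eH\preceq H\quad\text{for all unit vectors }e.
\end{equation}

\begin{lemma}\label{lem:pert}
Let $F$ be $\tau$-regular with $\tau\ge d$. Let $U:=F^*$, and let $\rho$ be the law with density proportional to $e^{-U}$. Let $\phi\colon\R^d\to\R$ be $L$-Lipschitz.
\begin{enumerate}
\item[(i)] If $L\le\tau/4$, then the law $\rho^\phi$ with density proportional to $e^{-U+\phi(\nabla U)}$ satisfies $\W(\rho,\rho^\phi)\le2L$.
\item[(ii)] For any $L$ and any $f\in C_c^\infty(\R^d)$, one has
$|\Cov_\rho(f,\phi(\nabla U))|\le2L\int|\nabla f|\,d\rho$.
\end{enumerate}
\end{lemma}

The proof uses the mirror Langevin diffusion \cite{zhang,chewi} and transports mass along its flow, in the manner of Kim and Milman \cite{km}; see \cite{fms} for that method with log-Lipschitz perturbations. For perturbations of strongly log-concave laws that are log-Lipschitz in $x$, bounds on $\W$ are given in \cite{kmp}, and inequalities similar to (ii) in \cite{ccl}. Here $\phi$ is Lipschitz in the dual variable $\theta=\nabla U(x)$, and no upper bound on $H$ enters the estimate.

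Next we normalize the problem. Passing to the affine hull of the support of $S$ can only decrease $R$, so we assume that this hull is $\R^d$. By rescaling, assume that $y_1+\dots+y_d=d$. Write
\[
S=V+T,\qquad V:=\sum_{i\le d}X_i,\qquad T:=\sum_{i>d}X_i.
\]
Then $y_i\le1$ for $i>d$, and the support of $V$ has diameter at most $d$. After a translation, $|V|\le d$ as well.

Let $\mu$ be the law of $T$, and let $\nu:=\nu_S$. Let $\mu_t$ and $\nu_t$ be their convolutions with the normal law $\mathrm N(0,t)$ on $\R^d$, with densities $p_t$ and $q_t$. Put $\La:=\La_T$, $\Si:=\nabla^2\La$, and
\begin{gather*}
\Ga_t:=(\Si+t)^{-1},\qquad\psi_t:=\tfrac12\ln\det(\Si+t),\\
F_t(\theta):=\La(\theta)+\tfrac t2|\theta|^2-\psi_t(\theta),\qquad H_t:=\nabla^2F_t,\qquad U_t:=F_t^*.
\end{gather*}
Let $\rho_t$ denote the probability density proportional to $e^{-U_t}$, and also the corresponding law. It is a version of the saddlepoint approximation to $\mu_t$. Finally, let $t_0:=\kappa d$, where $\kappa\ge200$ is an absolute constant large enough for the next two lemmas.

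\begin{lemma}\label{lem:reg}
For $t\ge t_0$ the function $F_t$ is $\frac t2$-regular, $|\nabla\psi_t|\le d/2$, and $\|\nabla^2\psi_t\|\le t/2$. The function $g_t:=\frac12\tr(H_t^{-1}-\Ga_t)$ is bounded and $Cd^2t^{-2}$-Lipschitz.
\end{lemma}

\begin{lemma}\label{lem:p}
For $t\ge t_0$ one has $|\nabla\ln p_t+\nabla U_t|\le Cd\,t^{-3/2}$ on $\R^d$.
\end{lemma}

\begin{lemma}\label{lem:q}
Let $t\ge t_0$, $x\in\R^d$, $\theta:=\nabla U_t(x)$ and $z:=\nabla\ln q_t(x)+\theta$. Then $|(\Si(\theta)+t)z|\le4d$. In particular, $|z|\le4d/t$.
\end{lemma}

The error in Lemma~\ref{lem:p} need not be small in the directions of large variance, on the scale required by Lemma~\ref{lem:pert}(i). But it is integrable in $t$, and this gives the following.

\begin{lemma}\label{lem:flow}
$\W(\mu_{t_0},\rho_{t_0})\le Cd$.
\end{lemma}

The last lemma serves to remove the smoothing. For a law $\pi$, let $\pi_{[u]}$ denote the tilted law, proportional to $e^{\ip ux}\pi(dx)$.

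\begin{lemma}\label{lem:dec}
Let $\pi$ be $t$-strongly log-concave, and let $\pi'$ be any law on $\R^d$ with all exponential moments finite. Suppose that for every $u\in\R^d$ the means of $\pi_{[u]}$ and $\pi'_{[u]}$ are at distance at most $\delta$. Then $\W(\pi,\pi')\le14\delta+42\sqrt{td}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Since $|S-T|\le d$, it is enough to show that $\W(\mu,\nu)\le Cd$. Let $t:=t_0$.

The map $\nabla F_t$ is a diffeomorphism of $\R^d$ with inverse $\nabla U_t$. Put $\phi:=\ln(q_t/\rho_t)\circ\nabla F_t$. In the notation of Lemma~\ref{lem:q}, $\nabla\phi(\theta)=H_t(\theta)z$. So, by Lemmas~\ref{lem:reg} and \ref{lem:q},
\[
|\nabla\phi|\le|(\Si+t)z|+\|\nabla^2\psi_t\|\,|z|\le6d\le t/8.
\]
Lemma~\ref{lem:pert}(i) gives $\W(\nu_t,\rho_t)\le12d$. By Lemma~\ref{lem:flow}, there are therefore r.v.'s $\xi\sim\mu_t$ and $\xi'\sim\nu_t$ with $|\xi-\xi'|\le Cd$ a.s.

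For $x\in\R^d$, let $\mu^x$ and $\nu^x$ be the laws proportional to $e^{-|s-x|^2/(2t)}\mu(ds)$ and $e^{-|s-x|^2/(2t)}\nu(ds)$. By Bayes' formula, $\mu=\E\mu^\xi$ and $\nu=\E\nu^{\xi'}$. The means of $\mu^x$ and $\nu^x$ are
\[
a_\mu(x)=x+t\nabla\ln p_t(x),\qquad a_\nu(x)=x+t\nabla\ln q_t(x).
\]
By Lemmas~\ref{lem:p} and \ref{lem:q}, $|a_\mu-a_\nu|\le Cd$ on $\R^d$. The law $\nu^x$ is $t$-strongly log-concave, and the Jacobian matrix of $a_\nu$ is the covariance matrix of $\nu^x$ divided by $t$. So $a_\nu$ is $1$-Lipschitz, by (F2).

Tilting $\mu^x$ by $u$ gives $\mu^{x+tu}$, and similarly for $\nu^x$. Moreover,
\[
|a_\mu(\xi+tu)-a_\nu(\xi'+tu)|\le Cd+|\xi-\xi'|\le Cd\quad\text{for all }u.
\]
Since $\sqrt{td}=\sqrt\kappa\,d$, Lemma~\ref{lem:dec} gives $\W(\mu^\xi,\nu^{\xi'})\le Cd$ a.s. Hence, for closed $A$,
\[
\mu(A)=\E\mu^\xi(A)\le\E\nu^{\xi'}(A^{Cd})=\nu(A^{Cd}).
\]
By (F1), this proves \eqref{eq:main}. Inequalities \eqref{eq:sets} follow at once.
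\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:opt}]
(i) Take linearly independent unit vectors $v_1,\dots,v_d$ whose first coordinates are at least $1/2$. Let $S=\sum_j\xi_jv_j$, with independent Bernoulli $\xi_j$ of mean $p:=1/(1+e^4)$. By affine invariance, $Y=\sum_jY_jv_j$, where the $Y_j$ are independent with density proportional to $e^{-4u}u^{-u}(1-u)^{u-1}$ on $[0,1]$. The factor after $e^{-4u}$ lies in $[1,2]$, so that
\[
\E Y_j\ge\frac12\Big(\frac14-\frac1{e^4-1}\Big)>p+0.09.
\]
Thus $|\E Y-\E S|>d/25$.

(ii) Let $S$ be uniform on $\{0,1\}^d$, and suppose that $|S-Y|\le r$ a.s. The support of $Y$ is convex and comes within $r$ of two opposite vertices. So it contains a point within $r$ of the center of the cube. That point is also within $r$ of some vertex, whence $2r\ge\sqrt d/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BM}]
By inner regularity, assume that $A_0$ and $A_1$ are compact, and let $A:=(1-\alpha)A_0+\alpha A_1$. Then $A^R=(1-\alpha)A_0^R+\alpha A_1^R$. By \eqref{eq:main} and Pr\'ekopa's theorem \cite{prek},
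\[
\PP(S\in A^{2R})\ge\nu_S(A^R)\ge\nu_S(A_0^R)^{1-\alpha}\nu_S(A_1^R)^\alpha.
\]
It remains to use \eqref{eq:sets}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iso}]
The variance of $\xi_i$ is at most $1$ under any tilting, so $\nabla^2\La_S\preceq\si^2$ on $\R^d$. By duality, $I_S(x)-|x|^2/(2\si^2)$ is convex. So $\nu_S$ is $\si^2$-strongly log-concave on its affine hull. By \eqref{eq:main} and (F2),
\[
\PP(S\in A^{2R+r})\ge\nu_S(A^{R+r})\ge\Phi\big(\Phi^{-1}(\nu_S(A^R))+r/\si\big),
\]
and $\nu_S(A^R)\ge\PP(S\in A)$. For the last claim take $A=\{f\le m\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ID}]
Approximate the Poisson jumps of $\eta$ by Bernoulli summands and its normal component by Rademacher sums. This gives sums $S_k$ with all $y_i\le2y$ such that $\La_{S_k}\to\La_\eta$ pointwise, and hence locally uniformly. Then $S_k\to\eta$ in distribution, and $I_{S_k}\to I_\eta$ off the boundary of the convex set $\{I_\eta<\infty\}$ \cite[Theorems~7.17 and 11.34]{rw}. Also, $I_{S_k}(x)\ge|x|-\max_{|\theta|=1}\La_{S_k}(\theta)$. So $\nu_{S_k}\to\nu_\eta$ by dominated convergence, and we pass to the limit in Theorem~\ref{th:main}.
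\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:PU}]
By Corollary~\ref{cor:ID},
\[
G(x+2C_0y)\le\PP(\eta\ge x)\le G(x-2C_0y).
\]
The function $G$ is log-concave, so the last expression also majorizes $\PP^{\mathsf{LC}}(\eta\ge x)$. The upper bound now follows from \eqref{eq:pin}, which holds for all $S\in\mathcal S$ and all real $x$ \cite[Corollary~2.6]{pin09}. The lower bound follows because the law of $\eta$ is continuous and is a weak limit of laws of sums in $\mathcal S$ \cite[Lemma~4.9]{pin09}.
\end{proof}

\subsection{Proofs of the lemmas}\label{proofs2}

\begin{proof}[Proof of Lemma~\ref{lem:pert}]
(i) The function $U$ is smooth, and $\nabla^2U=H^{-1}(\nabla U)$ lies between two positive constants. By truncation, mollification and dominated convergence, we may assume that $\phi$ and all its derivatives are bounded. Put $a:=H^{-1}$ and
\[
\LL h(\theta):=\tr\big(a(\theta)\nabla^2h(\theta)\big)-\ip\theta{\nabla h(\theta)}.
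\]
This is the generator of the diffusion $d\Theta_s=-\Theta_s\,ds+\sqrt{2a(\Theta_s)}\,dB_s$, whose coefficients are smooth with bounded derivatives. Hence the function $h_s(\theta):=\E(e^{\phi(\Theta_s)}\mid\Theta_0=\theta)$ is a smooth solution of $\partial_sh_s=\LL h_s$. It lies between $\inf e^\phi$ and $\sup e^\phi$, and its derivatives in $\theta$ are bounded on bounded time intervals. We claim that
\begin{equation}\label{eq:decay}
|\nabla\ln h_s|\le Le^{-s/2}.
\end{equation}

Let $u:=\ln h_s$, $v:=\nabla u$, $M:=\nabla^2u$ and $w:=|v|^2$. Then $\partial_su=\LL u+\ip{av}v$. Differentiating this equation in the direction $v$ gives
\[
\tfrac12\partial_sw=\tfrac12\LL w+\ip{av}{\nabla w}-w-\tr(MaM)+\tr\big((\partial_va)M\big)+\ip{(\partial_va)v}v.
\]
By \eqref{eq:reg}, $\|a\|\le1/\tau$ and $\partial_va=a^{1/2}Na^{1/2}$ with $\|N\|\le|v|$. Therefore $\ip{(\partial_va)v}v\le w^{3/2}/\tau$ and, with the Hilbert--Schmidt norm,
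\[
\tr\big((\partial_va)M\big)\le\|a^{1/2}N\|_{\rm HS}\,\|a^{1/2}M\|_{\rm HS}\le\frac{d}{4\tau}\,w+\tr(MaM).
\]
Thus
\[
\partial_sw\le\LL w+2\ip{av}{\nabla w}+\Psi(w),\qquad
\Psi(w):=-2w\Big(1-\frac d{4\tau}-\frac{\sqrt w}\tau\Big).
\]
Since $\tau\ge d$ and $L\le\tau/4$, the function $\bar w(s):=L^2e^{-s}$ satisfies $\bar w'\ge\Psi(\bar w)$. Also, $\Psi$ is locally Lipschitz on $[0,\infty)$. So, on any bounded time interval, $\omega:=w-\bar w$ is bounded and satisfies
\[
\partial_s\omega\le\LL\omega+2\ip{av}{\nabla\omega}+c\,\omega,\qquad\omega|_{s=0}\le0,
\]
with bounded $av$ and $c$. Apply the maximum principle to $\omega-\epsilon e^{ks}(1+|\theta|^2)$ with $k$ large, and let $\epsilon\downarrow0$. This gives $\omega\le0$, which is \eqref{eq:decay}.

Now let $f_s(x):=h_s(\nabla U(x))e^{-U(x)}$. Since $\nabla^2U=a(\nabla U)$, we have
\[
\dv\big(e^{-U}(\nabla h_s)(\nabla U)\big)=e^{-U}(\LL h_s)(\nabla U)=\partial_sf_s.
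\]
So $f_s$ solves the continuity equation with the smooth velocity field $-(\nabla\ln h_s)(\nabla U)$. Hence the measure $f_s\,dx$ is the image of $f_0\,dx$ under the flow of this field. By \eqref{eq:decay}, the flow moves each point by at most $\int_0^\infty Le^{-s/2}ds=2L$. Again by \eqref{eq:decay}, $h_s(\theta)/h_s(0)\to1$ boundedly as $s\to\infty$. So the normalized $f_s$ converges to $\rho$, while the normalized $f_0$ is $\rho^\phi$. This proves (i).

(ii) Apply (i) to $\epsilon\phi$, with small $\epsilon>0$. By Taylor's formula,
\[
\Big|\int f\,d\rho^{\epsilon\phi}-\int f\,d\rho\Big|\le2\epsilon L\int|\nabla f|\,d\rho+o(\epsilon).
\]
Divide by $\epsilon$ and let $\epsilon\downarrow0$.
\end{proof}

In the next three proofs we fix $\theta$ and let $\bar X_i$ be independent r.v.'s obtained by tilting the law of $X_i$ by $\theta$ and then centering it. Let $\bar V$, $\bar T$ and $\bar S$ be the corresponding sums. All sums over $i$ and $j$ run over the indices greater than $d$. For these, $|\bar X_i|\le1$ and $\Si(\theta)=\sum_i\E\bar X_i\bar X_i^{\top}$.

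\begin{proof}[Proof of Lemma~\ref{lem:reg}]
Take unit vectors $e_1,\dots,e_k$ and any vector $u$. Then $\ip{(\partial_{e_1}\cdots\partial_{e_k}\Si)u}u$ is the sum over $i$ of the joint cumulants of
\[
\ip u{\bar X_i},\ \ip u{\bar X_i},\ \ip{e_1}{\bar X_i},\dots,\ip{e_k}{\bar X_i}.
\]
The last $k$ variables are bounded by $1$. So each product of moments in the expansion of this cumulant is at most $\E\ip u{\bar X_i}^2$ in absolute value. Therefore
\begin{equation}\label{eq:cum}
-c_k\Si\preceq\partial_{e_1}\cdots\partial_{e_k}\Si\preceq c_k\Si,
\end{equation}
where $c_k$ depends only on $k$, and $c_1=1$.

For $k\ge1$, the derivative $\partial_{e_1}\cdots\partial_{e_k}\psi_t$ is a fixed linear combination of traces of products of matrices $\Ga_t^{1/2}\Si'\Ga_t^{1/2}$, where $\Si'$ is a derivative of $\Si$. By \eqref{eq:cum}, it is bounded by $d$ times a constant depending only on $k$. In particular,
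\begin{equation}\label{eq:b}
\nabla\psi_t(\theta)=\tfrac12\sum_i\E\ip{\Ga_t\bar X_i}{\bar X_i}\bar X_i,\qquad
|\nabla\psi_t|\le\tfrac12\tr(\Ga_t\Si)\le\tfrac d2.
\end{equation}
Also, for a unit vector $e$, both $\|\nabla^2\psi_t\|$ and $\|\partial_e\nabla^2\psi_t\|$ are at most $Cd$, which is at most $t/2$ if $\kappa$ is large. Hence $H_t\succeq\Si+t/2$ and $\pm\partial_eH_t\preceq\Si+t/2$. Since $\Si\preceq n$, each derivative of $F_t$ of order at least $2$ is bounded. So $F_t$ is $\frac t2$-regular.

Finally, $g_t=\frac12\tr(H_t^{-1}\,\nabla^2\psi_t\,\Ga_t)$. The norms of $H_t^{-1}$, $\partial_eH_t^{-1}$, $\Ga_t$ and $\partial_e\Ga_t$ are at most $2/t$. Thus $|g_t|$ and $|\partial_eg_t|$ are at most $Cd^2t^{-2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:p}]
Fix $x$ and let $\theta:=\nabla U_t(x)$, $\Si:=\Si(\theta)$, $\Ga:=\Ga_t(\theta)$ and $b:=\nabla\psi_t(\theta)$. Then $x=\nabla\La(\theta)+t\theta-b$. Let $\bar p$ be the density of the law of $\bar T$ convolved with $\mathrm N(0,t)$. Completing the square gives
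\begin{equation}\label{eq:tilt}
p_t(x')=\mathrm{const}\cdot e^{-\ip\theta{x'}}\,\bar p\big(x'-\nabla\La(\theta)-t\theta\big)\quad\text{for all }x'.
\end{equation}
So we have to show that $|\nabla\ln\bar p(-b)|\le Cd\,t^{-3/2}$.

Let $\varphi_i$ be the characteristic function of $\bar X_i$, and let $\varphi:=\prod_i\varphi_i$. Let $\zeta(\xi)$ denote either $1$ or $\sqrt t\,\ip e\xi$, with a unit vector $e$. Put
\[
D:=(2\pi)^{d/2}\sqrt{\det\Ga},\qquad
J(\zeta):=\frac1D\int_{\R^d}\zeta(\xi)\,\varphi(\xi)\,e^{\mathrm i\ip\xi b-t|\xi|^2/2}\,d\xi.
\]
Let $\E_\gamma$, $\PP_\gamma$ and $\|\cdot\|_k$ refer to $\xi\sim\mathrm N(0,\Ga)$. We shall prove that
\begin{equation}\label{eq:J}
J(\zeta)=\E_\gamma\zeta+O(d/t).
\end{equation}
This suffices. Indeed, by Fourier inversion, $\sqrt t\,|\partial_e\ln\bar p(-b)|$ is the modulus of the ratio of the two integrals $J$, and $|J(1)|\ge1/2$ for large $\kappa$.

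Write $g:=\Ga^{-1/2}\xi$, so that $|g|^2=\ip{\Si\xi}\xi+t|\xi|^2$, and let $\mathcal C:=\{\xi\colon|g|^2\le t/25\}$.

\emph{Step 1: the integral outside $\mathcal C$.} As is usual for concentration functions \cite{esseen}, we use the bound
\[
|\varphi|\le\tilde\varphi:=\exp\Big\{-\frac12\sum_i(1-|\varphi_i|^2)\Big\}.
\]
Here $\tilde\varphi$ is the characteristic function of a compound Poisson r.v.\ $P$. Hence
\[
m(s):=\int\tilde\varphi(\xi)e^{-s|\xi|^2/2}d\xi=(2\pi/s)^{d/2}\E e^{-|P|^2/(2s)},
\]
and so $m(t/2)\le2^{d/2}m(t)$.

Let $\bar X_i'$ be an independent copy of $\bar X_i$. For $|\xi|\le1$ we have $|\ip\xi{\bar X_i-\bar X_i'}|\le1$, whence
\[
1-|\varphi_i(\xi)|^2=\E\big(1-\cos\ip\xi{\bar X_i-\bar X_i'}\big)\ge\tfrac{11}{12}\E\ip\xi{\bar X_i}^2.
\]
Thus $\tilde\varphi(\xi)e^{-t|\xi|^2/2}\le e^{-|g|^2/3}$ for $|\xi|\le1$. It follows that
\[
m(t)\le(3/2)^{d/2}D+e^{-t/4}m(t/2)\le(3/2)^{d/2}D+\tfrac12m(t),
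\]
and therefore $m(t/2)\le2\cdot3^{d/2}D$. So the set $\{|\xi|>1\}$ contributes at most $2(1+\sqrt t)3^{d/2}e^{-t/4}$ to $|J(\zeta)|$. The set $\{|\xi|\le1\}\setminus\mathcal C$ contributes at most $(1+\sqrt t)3^{d/2}e^{-t/150}$. Also, $\PP_\gamma(\mathcal C^c)^{1/2}\le2^{d/4}e^{-t/200}$. Since $t\ge200d$, all three quantities are $O(1/t)$.

\emph{Step 2: expansion on $\mathcal C$.} On $\mathcal C$ we have $|\xi|\le1$, so that $|\varphi_i-1|\le\frac12\E\ip\xi{\bar X_i}^2\le\frac12$. Taylor's formula gives
\[
\ln\varphi(\xi)+\mathrm i\ip\xi b=-\tfrac12\ip{\Si\xi}\xi-\mathrm i\chi(\xi)+\Delta(\xi),\qquad|\Delta|\le Q/3,
\]
where, in view of \eqref{eq:b},
\[
\chi(\xi):=\frac16\sum_i\E\Big(\ip\xi{\bar X_i}^3-3\ip{\Ga\bar X_i}{\bar X_i}\ip\xi{\bar X_i}\Big),\qquad
Q(\xi):=\sum_i\E\ip\xi{\bar X_i}^4.
\]
Hence $J(\zeta)=\E_\gamma\zeta e^{-\mathrm i\chi+\Delta}\mathbf 1_{\mathcal C}+O(1/t)$.

The polynomial $\chi$ belongs to the third Wiener chaos of $\mathrm N(0,\Ga)$; this is the reason for including $\psi_t$ in $F_t$. So $\E_\gamma\zeta\chi=0$. Since $|\ip{\Ga\bar X_i}{\bar X_j'}|\le1/t$,
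\[
\|\chi\|_2^2=\frac16\sum_{i,j}\E\ip{\Ga\bar X_i}{\bar X_j'}^3\le\frac1{6t}\tr(\Ga\Si\Ga\Si)\le\frac d{6t}.
\]
By hypercontractivity, $\|\chi\|_4^2\le Cd/t$.

\emph{Step 3: the remainder.} We have $\sum_i\E\ip{\Ga\bar X_i}{\bar X_i}^2\le d/t$. Hence $\E_\gamma Q\le3d/t$ and, by Minkowski's inequality, $\|Q\|_4\le Cd/t$.

The function $N:=Q^{1/4}$ is a seminorm of $g$. Since $Q\le|\xi|^2\ip{\Si\xi}\xi\le|g|^4/t$, it is $t^{-1/4}$-Lipschitz in $g$. Also, $\E_\gamma N\le1/2$. By Gaussian concentration, $K:=t^{1/4}(N-\frac12)_+$ satisfies $\PP_\gamma(K>s)\le e^{-s^2/2}$, so that $\E_\gamma e^{K^2/4}\le2$.

On $\mathcal C$ one has $N^2\le\sqrt t/25$, and if $N\ge1$ then $N^2\le4K^2/\sqrt t$. So $Q\le1+4K^2/25$ on $\mathcal C$, and $\E_\gamma e^{4Q/3}\mathbf 1_{\mathcal C}\le2e^{4/3}$. By H\"older's inequality,
\[
\|(e^\Delta-1)\mathbf 1_{\mathcal C}\|_2\le\|Q\|_4\,\|e^{Q/3}\mathbf 1_{\mathcal C}\|_4\le Cd/t.
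\]

Finally, $\|\zeta\|_2\le1$ and $|e^{-\mathrm i\chi}-1+\mathrm i\chi|\le\chi^2/2$. Therefore
\[
\big|\E_\gamma\zeta e^{-\mathrm i\chi+\Delta}\mathbf 1_{\mathcal C}-\E_\gamma\zeta\big|
\le\|(e^\Delta-1)\mathbf 1_{\mathcal C}\|_2+\PP_\gamma(\mathcal C^c)^{1/2}+\tfrac12\|\chi\|_4^2\le Cd/t,
\]
which proves \eqref{eq:J}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:q}]
Let $\Si:=\Si(\theta)$. Tilting $\nu_S$ by $\theta$ and translating it by $-\nabla\La_S(\theta)$ gives $\nu_{\bar S}$, as is seen from \eqref{eq:LaI}. So, as in \eqref{eq:tilt}, $z=\nabla\ln\bar q(-\beta)$, where $\bar q$ is the density of $\nu_{\bar S}*\mathrm N(0,t)$ and
\[
\beta:=\nabla\psi_t(\theta)+\nabla\La_V(\theta),\qquad|\beta|\le3d/2.
\]
That is, $z=(\E Z+\beta)/t$, where $Z$ has a density proportional to
\begin{equation}\label{eq:post}
\exp\big\{-I_{\bar S}(u)-|u+\beta|^2/(2t)\big\}.
\end{equation}

Take $\lambda\in\R^d$ and $i>d$, and put $\omega:=\ip\lambda{\bar X_i}-\La_{\bar X_i}(\lambda)$. Since $\E\bar X_i=0$,
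\[
\nabla\La_{\bar X_i}(\lambda)-\E\ip\lambda{\bar X_i}\bar X_i=\E(e^\omega-1-\omega)\bar X_i.
\]
The norm of the right-hand side is at most $\E(e^\omega-1-\omega)=\La_{\bar X_i}(\lambda)$. Also, $|\nabla\La_{\bar V}|\le d$ and $\La_{\bar V}\ge0$. Summing over $i$ and using the convexity of $\La_{\bar S}$, we obtain
\begin{equation}\label{eq:key}
|\nabla\La_{\bar S}(\lambda)-\Si\lambda|\le d+\La_{\bar S}(\lambda)\le d+\ip\lambda{\nabla\La_{\bar S}(\lambda)}.
\end{equation}

To be able to integrate by parts, replace $I_{\bar S}$ in \eqref{eq:post} by $I_\epsilon:=(\La_{\bar S}+\epsilon|\cdot|^2/2)^*$, where $\epsilon>0$. This function is smooth and nonnegative, and it has a Lipschitz gradient. Let $Z_\epsilon$ and $z_\epsilon$ correspond to $Z$ and $z$, and put $\lambda:=\nabla I_\epsilon(Z_\epsilon)$. Then $Z_\epsilon=\nabla\La_{\bar S}(\lambda)+\epsilon\lambda$, and \eqref{eq:key} gives
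\[
|Z_\epsilon-(\Si+\epsilon)\lambda|\le d+\ip\lambda{Z_\epsilon}.
\]
Integration by parts yields $\E\lambda=-z_\epsilon$ and
\[
\E\ip\lambda{Z_\epsilon}=d-\E\ip{Z_\epsilon}{Z_\epsilon+\beta}/t\le d+|\beta|^2/(4t).
\]
Since $\E Z_\epsilon=tz_\epsilon-\beta$, it follows that
\[
|(\Si+\epsilon+t)z_\epsilon|\le|\beta|+2d+|\beta|^2/(4t)\le4d.
\]
As $\epsilon\downarrow0$, one has $I_\epsilon\uparrow I_{\bar S}$. So $z_\epsilon\to z$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
Let $t\ge t_0$ and $\theta=\nabla U_t(x)$. Then
\[
\partial_tU_t(x)=-(\partial_tF_t)(\theta)=-\tfrac12|\theta|^2+\tfrac12\tr\Ga_t(\theta),\qquad\nabla^2U_t(x)=H_t(\theta)^{-1}.
\]
Put $v_t:=\frac12\nabla U_t$. Then $\dv(v_te^{-U_t})=\frac12(\tr H_t^{-1}-|\theta|^2)e^{-U_t}$, and so
\[
\partial_te^{-U_t}+\dv(v_te^{-U_t})=g_t(\nabla U_t)\,e^{-U_t}.
\]
After normalization this becomes
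\begin{equation}\label{eq:source}
\partial_t\rho_t+\dv(v_t\rho_t)=\Big(g_t(\nabla U_t)-\int g_t(\nabla U_t)\,d\rho_t\Big)\rho_t.
\end{equation}

Fix $t_1>t_0$. By Lemmas~\ref{lem:pert}(ii) and \ref{lem:reg}, for all $f\in C_c^\infty((t_0,t_1)\times\R^d)$,
\[
\Big|\int_{t_0}^{t_1}\Cov_{\rho_t}\big(f_t,g_t(\nabla U_t)\big)\,dt\Big|
\le\int_{t_0}^{t_1}\frac{Cd^2}{t^2}\int|\nabla f_t|\,d\rho_t\,dt.
\]
By the Hahn--Banach theorem, the integral on the left equals $\iint\ip{w_t}{\nabla f_t}\,d\rho_t\,dt$ for some Borel vector field $w$ with $|w_t|\le Cd^2t^{-2}$. So \eqref{eq:source} says that $\rho_t$ solves the continuity equation with velocity $v_t+w_t$.

By the heat equation, $\mu_t$ solves the continuity equation with velocity $-\frac12\nabla\ln p_t=v_t+w_t'$. Here $|w_t'|\le Cd\,t^{-3/2}$, by Lemma~\ref{lem:p}.

Let $(x_t)$ and $(x_t')$ be the random paths given by (F3) for $(\rho_t)$ and $(\mu_t)$. Couple them so that $\PP(x_{t_1}\ne x'_{t_1})$ equals the total variation distance $\epsilon(t_1)$ between $\rho_{t_1}$ and $\mu_{t_1}$. Since $U_t$ is convex, $\ip{v_t(x)-v_t(x')}{x-x'}\ge0$. Therefore
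\[
\frac d{dt}|x_t-x_t'|\ge-Cd^2t^{-2}-Cd\,t^{-3/2}\quad\text{for almost all }t.
\]
On the event $\{x_{t_1}=x'_{t_1}\}$ this gives
\[
|x_{t_0}-x'_{t_0}|\le Cd^2/t_0+Cd/\sqrt{t_0}\le Cd.
\]
Thus $\mu_{t_0}(A)\le\rho_{t_0}(A^{Cd})+\epsilon(t_1)$ for all closed $A$.

By (F1), it remains to check that $\epsilon(t)\to0$ as $t\to\infty$. The r.v.\ $T$ is bounded, and $|\nabla\psi_t|\le d/2$. So both $\nabla\ln p_t(x)$ and $\nabla\ln\rho_t(x)$ differ from $-x/t$ by at most $c/t$, where $c$ does not depend on $t$ or $x$. Hence, after rescaling by $\sqrt t$, both laws converge in total variation to the standard normal law.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dec}]
Let $\ell$ be the cumulant generating function of $\pi$, and let $r:=2\delta+6\sqrt{td}$. Let each of $\alpha$ and $\alpha'$ stand for either $\pi$ or $\pi'$. By assumption, the cumulant generating function of $\alpha$ differs from $\ell$ by a $\delta$-Lipschitz function vanishing at $0$. By (F2), $\nabla^2\ell\preceq t$. Hence, for all $u$ and $v$,
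\[
\ln\int e^{\ip v{x-\nabla\ell(u)}}\alpha_{[u]}(dx)\le\delta|v|+t|v|^2/2.
\]
Take a $\frac12$-net of the unit sphere with at most $5^d$ points, and apply the Chernoff bound in each of its directions. This gives
\begin{equation}\label{eq:conc}
\alpha_{[u]}\big(B(\nabla\ell(u),r)\big)\ge1-5^de^{-9d/2}\ge\tfrac12.
\end{equation}

\emph{Step 1: balls.} We claim that $\alpha(B(z,r))\le2\alpha'(B(z,4r))$ for all $z$. Assume that the left-hand side is positive. For every $u$,
\begin{equation}\label{eq:ball}
\alpha(B(z,r))\le\exp\big\{\ell(u)-\ip uz+(\delta+r)|u|\big\}.
\end{equation}
So the concave function $\ip uz-\ell(u)-2(\delta+r)|u|$ tends to $-\infty$ as $|u|\to\infty$. Let $u$ be a point of its maximum, and put $m:=\nabla\ell(u)$. Then
\[
|z-m|\le2(\delta+r)\le3r,\qquad\ip u{z-m}=2(\delta+r)|u|.
\]
By \eqref{eq:conc},
\begin{align*}
\alpha'(B(m,r))&\ge\tfrac12\exp\big\{\ell(u)-\ip um-(\delta+r)|u|\big\}\\
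&=\tfrac12\exp\big\{\ell(u)-\ip uz+(\delta+r)|u|\big\}.
\end{align*}
Together with \eqref{eq:ball}, this proves the claim.

\emph{Step 2: Borel sets.} Cover a Borel set $A$ by the balls $B(z_j,r)$, where $\{z_j\}$ is a maximal $r$-separated subset of $A$. No point lies in more than $9^d$ of the balls $B(z_j,4r)$. So, by Step~1,
\begin{equation}\label{eq:crude}
\alpha(A)\le K\alpha'(A^{4r}),\qquad K:=2\cdot9^d.
\end{equation}

\emph{Step 3: removing the factor $K$.} If $s\ge0$ and $a+s\le0$, then $\Phi(a+s)\ge e^{s^2/2}\Phi(a)$, as is seen by comparing the normal densities. Since $r^2/(2t)\ge18d\ge\ln K$, (F2) shows that
\begin{equation}\label{eq:grow}
\pi(A^r)\le\tfrac12\quad\text{implies}\quad\pi(A^r)\ge K\pi(A).
\end{equation}

Now let $A$ be closed. If $\pi(A^{5r})\le\frac12$, then \eqref{eq:grow} and \eqref{eq:crude} give
\[
\pi(A^{5r})\ge K\pi(A^{4r})\ge\pi'(A).
\]
Otherwise, put $A_1:=\R^d\setminus A^{7r}$. The set $A_1^r$ does not meet $A^{5r}$, so that $\pi(A_1^r)\le\frac12$. The set $A_1^{5r}$ does not meet $A$. Hence
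\[
K\pi(A_1)\le\pi(A_1^r)\le K\pi'(A_1^{5r})\le K\big(1-\pi'(A)\big).
\]
In both cases $\pi'(A)\le\pi(A^{7r})$, and the lemma follows by (F1).
\end{proof}

\end{document}
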